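\documentclass[12pt]{amsart}

\usepackage[margin = 1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\pn}{\mathcal{P}_n}
\newcommand{\Jul}{\mathcal{J}}
\newcommand{\hd}{\dim_{\mathrm{hyp}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}


\title[Hausdorff dimension for neutral quadratic polynomials]{On the Hausdorff dimension of Julia sets of neutral quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Julia set of $e^{2\pi i\theta}z+z^2$ has Hausdorff dimension two for every irrational $\theta$ with unbounded partial quotients, and hence for almost every $\theta$. This is the converse of a theorem of McMullen.
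\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the \textit{neutral quadratic polynomials}
\[ P_\theta(z) = e^{2\pi i\theta}z+z^2, \qquad \theta\in(0,1)\setminus\mathbb{Q}. \]
The \textit{Julia set} $\Jul_\theta$ is the boundary of the set of points with bounded orbit. If $P_\theta$ is conformally conjugate to a rotation near the origin, the largest domain on which this happens is the \textit{Siegel disk}. The rotation number $\theta$ is of \textit{bounded type} if the partial quotients of its continued fraction are bounded. Such numbers form a set of Lebesgue measure zero.

For $\theta$ of bounded type, Petersen \cite{Pe} showed that $\Jul_\theta$ is locally connected and has zero area, and McMullen \cite{McM} proved that its Hausdorff dimension satisfies $\dim_H(\Jul_\theta)<2$. Petersen and Zakeri \cite{PZ} extended the first result to almost every $\theta$. This leaves the question of how far the second one extends, and in particular of what the dimension is for a typical rotation number.

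We show that McMullen's theorem does not extend to any other rotation number. A compact forward invariant set is \textit{hyperbolic} if some iterate of the map has derivative of modulus greater than one on it. Following Shishikura \cite{Sh}, the \textit{hyperbolic dimension} $\hd(P_\theta)$ is the supremum of the Hausdorff dimensions of these sets. It is at most $\dim_H(\Jul_\theta)$.

\begin{thm}
\label{thm: main}
If $\theta$ is irrational and not of bounded type, then
\[ \dim_H(\Jul_\theta) = \hd(P_\theta) = 2. \]
\end{thm}

\begin{cor}
The following hold.
\begin{enumerate}
\item For irrational $\theta$, we have $\dim_H(\Jul_\theta)<2$ if and only if $\theta$ is of bounded type.
\item For almost every $\theta$, the set $\Jul_\theta$ is locally connected, has zero area and has Hausdorff dimension two.
\item If a quadratic polynomial has a cycle of multiplier $e^{2\pi i\theta}$, with $\theta$ irrational and not of bounded type, then its Julia set has Hausdorff dimension two.
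\end{enumerate}
\end{cor}

The first two assertions combine Theorem \ref{thm: main} with \cite{McM} and \cite{PZ}. In the third, the polynomial has a renormalization which is quasiconformally conjugate to $P_\theta$ \cite{DH}, and quasiconformal maps preserve the class of sets of dimension two \cite{GV}.

The starting point of the proof is the method used by Trujillo \cite{Tr}, after Khanin \cite{Kh}, to estimate the dimension of the invariant measure of a critical circle map. When a partial quotient is large, the real bounds and Yoccoz's Lemma on almost parabolic maps show that the invariant measure concentrates on a very short interval in each long atom of the dynamical partition. They also bound from below the size of the atoms at all later levels. We apply both estimates to the circle map that $P_\theta$ induces on the \textit{outside} of its Siegel disk. The invariant measure is then the harmonic measure seen from the \textit{inside}, and its concentration forces many channels of the complement of the disk to run side by side. One of these channels must narrow very slowly, and this produces hyperbolic sets of dimension close to two. For some Liouville numbers the later levels are too irregular for this argument, and we replace one step by an argument in the parameter plane.

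The hyperbolic sets are constructed in Proposition \ref{prop: narrowing}. Neighbouring channels are compared in Propositions \ref{prop: tame} and \ref{prop: liouville}. The one deep result that we use is the uniform a priori bound of Dudko and Lyubich \cite{DL}, stated as Theorem \ref{thm: DL}.

We close this section with the related literature. Shishikura \cite{Sh} obtained hyperbolic dimension close to two from two successive parabolic bifurcations. His theorem gives the conclusion of Theorem \ref{thm: main} for a dense $G_\delta$ set of rotation numbers. Heinemann and Stratmann \cite{HS} used instead a single bifurcation of a parabolic point with many petals. The lattice of inverse branches in Proposition \ref{prop: narrowing} comes from these works. In both, the admissible size of the perturbation depends on the parabolic parameter, so they give no information on almost every $\theta$. Dimension two is also known when the Julia set has positive area, as in the examples of Buff and Ch\'eritat \cite{BC3} and under the arithmetic conditions of Qiao and Qu \cite{QQ}, and for non-Herman numbers of high type, by Cheraghi, DeZotti and Yang \cite{CDY}. These sets of rotation numbers have measure zero. To our knowledge, the dimension was not previously known for any set of $\theta$ of positive measure.

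The channels mentioned above are the \textit{parabolic fjords} of \cite{DL}, where their almost parabolic structure is described in terms of extremal width. For other recent developments of that theory see \cite{DLL, Lim}.

\section{Preliminaries}

Unless we say otherwise, $C$ and $c$ denote positive absolute constants, which may change from line to line. We write $x\lesssim y$ if $x\le Cy$, and $x\asymp y$ if $x \lesssim y\lesssim x$. The disk of centre $z$ and radius $r$ is $\D(z,r)$.

\subsection{Continued fractions}

Let $\theta=[a_1,a_2,\dots]$ have convergents $p_n/q_n$, and put $\delta_n=|q_n\theta-p_n|$. We will use the relations
\[ q_{n+1}=a_{n+1}q_n+q_{n-1},\qquad \delta_{n-1}=a_{n+1}\delta_n+\delta_{n+1},\qquad \frac{1}{2q_{n+1}}<\delta_n<\frac1{q_{n+1}}, \]
as well as $q_{n-1}p_n\equiv\pm1 \pmod{q_n}$. Call an index $n$ \textit{tame} if
\[ \log a_{j+1}\le (q_j/q_n)^{1/2}\qquad\text{for all } j>n. \]
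Since $q_{j+2}\ge 2q_j$, a tame index satisfies
\begin{equation}
\label{eq: tame_sum}
\sum_{j>n}\frac{q_n}{q_j}\,(1+\log a_{j+1})\le C.
\end{equation}

\begin{lem}
\label{lem: dichotomy}
If $\theta$ is not of bounded type, there is an infinite set $\mathcal N\subset\N$ along which $a_{n+1}\to\infty$ and for which one of the following holds:
\begin{itemize}
\item[(T)] every $n\in\mathcal N$ is tame;
\item[(L)] $\log a_{n+1}/\log q_n\to\infty$ along $\mathcal N$.
\end{itemize}
\end{lem}

\begin{proof}
If $a_{n+1}$ is unbounded over the tame indices we get (T). Otherwise no index with $a_{n+1}$ sufficiently large is tame. Start from such an index $n_0$ and write $L_k=\log a_{n_k+1}$. Inductively we find $n_{k+1}>n_k$ with
\[ L_{k+1}>(q_{n_{k+1}}/q_{n_k})^{1/2}\ge e^{L_k/2}\ge 2L_k. \]
Hence $\log q_{n_k}\le\log q_{n_0}+2k\log L_k=O\big((\log L_k)^2\big)$, which gives (L).
\end{proof}

\subsection{Univalent maps and Hausdorff dimension}
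\label{sc: univalent}

We give the upper half-plane $\HH$ the metric $|dw|/\im w$, with distance $d$. For a holomorphic function $\phi$ on $\HH$ put $\phi^\#(w)=|\phi'(w)|\im w$. If $\phi$ takes values in $\HH$, its hyperbolic derivative is $\|D\phi(w)\|=\phi^\#(w)/\im\phi(w)\le1$. For univalent $\phi$, Koebe's theorems give
\begin{equation}
\label{eq: koebe}
\begin{gathered}
\tfrac12\phi^\#(w)\le\dist\big(\phi(w),\partial\phi(\HH)\big)\le2\phi^\#(w),\\
\max\big\{\phi^\#(w'),\,|\phi(w')-\phi(w)|\big\}\le e^{2d(w,w')}\phi^\#(w),\\
|\phi(w')-\phi(w)|\asymp d(w,w')\,\phi^\#(w)\quad\text{if } d(w,w')\le1.
\end{gathered}
\end{equation}

\textbf{Boundary estimates.} We need two classical facts, which go back to Beurling; see \cite{Po, GM}.
\begin{itemize}
\item[(B1)] If $\phi$ is univalent on the unit disk and continuous on its closure, the set of boundary points $\xi$ with $|\phi(\xi)-\phi(0)|\ge R|\phi'(0)|$ has logarithmic capacity at most $R^{-1/2}$.
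\item[(B2)] If $Z$ is a bounded Jordan domain, $\xi\in Z$ and $z\notin Z$, the harmonic measure of $\partial Z\cap\D(z,r)$ in $Z$ seen from $\xi$ is at most $C(r/|\xi-z|)^{1/2}$.
\end{itemize}

\textbf{Maps that are real on an interval.} Let $\phi:\HH\to\HH$ be univalent, with continuous real boundary values on an open interval $J$. By reflection it is univalent on $\C_J=(\C\setminus\R)\cup J$. If $J$ and $\phi(J)$ are bounded, the Schwarz lemma shows that $\phi$ maps the half-disk with diameter $J$ into the half-disk with diameter $\phi(J)$. Nevanlinna's representation has two further consequences \cite{Do}. First, the Schwarzian derivative of $\phi$ is strictly positive on $J$ unless $\phi$ is an automorphism of $\HH$. Second, if $J$ is a half-line, then $\phi(w)/w$ has a limit as $w\to\infty$ non-tangentially in $\HH$, and it has the same limit along $J$.

\textbf{Limit sets.} Let $\Delta$ be a closed disk, and let $2\Delta$ be the concentric open disk of twice the radius. Suppose that $\phi_1,\dots,\phi_N$ are univalent on $2\Delta$, that they map $\Delta$ to disjoint subsets of its interior, and that $\sigma\le|\phi_j'|\le1/2$ on $\Delta$. Frostman's Lemma, applied to the uniform Bernoulli measure, shows that their limit set $\Lambda$ satisfies
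\begin{equation}
\label{eq: frostman}
\dim_H(\Lambda)\ge\frac{\log N}{\log(1/\sigma)}.
\end{equation}

The next lemma is a form of Ahlfors' length-area principle.

\begin{lem}
\label{lem: ahlfors}
There is an absolute constant $A$ with the following property. Let $\phi_1,\dots,\phi_M:\HH\to\C\setminus\{\zeta\}$ be univalent maps with disjoint images, and let $w_j(s)$, $s\ge0$, be geodesic rays of unit speed in $\HH$. Then, for all sufficiently large $s$,
\[ \sum_{j=1}^M\big(\log|\phi_j(w_j(s))-\zeta|\big)^2\le As^2. \]
\end{lem}

\begin{proof}
Let $L_j=\log(\phi_j-\zeta)$, and let $U_j$ be the $1$-neighbourhood of $w_j([0,s])$. By \eqref{eq: koebe} we have $L_j^\#\le2$, so $|\re L_j|\le3s$ on $U_j$ when $s$ is large. The sets $L_j(U_j)$ embed disjointly in $\C/2\pi i\Z$, so their total area is at most $12\pi s$. The mean value inequality gives
\[ \sum_j\int_0^sL_j^\#(w_j(t))^2\,dt\lesssim\sum_j\operatorname{area}L_j(U_j)\lesssim s. \]
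The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The external circle map}

In the rest of this section $\theta$ is of bounded type. The constants do not depend on $\theta$.

We conjugate $P_\theta$ by a translation to the even polynomial $f=f_\theta$ with critical point $0$. Its neutral fixed point is $\alpha=e^{2\pi i\theta}/2$. By the theorem of Douady, Ghys, Herman and \'Swi\k{a}tek \cite{Dou}, the Siegel disk $Z$ of $f$ is a Jordan domain with $0\in\partial Z$. Let $\Omega=\C\setminus\overline Z$. Then $f^{-1}(\Omega)=\Omega\setminus(-\overline Z)$, and $f$ maps this set onto $\Omega$ as an unbranched double covering.

Composing $w\mapsto e^{-2\pi iw}$ with a Riemann map gives a universal covering $\psi:\HH\to\Omega$ of period one. It extends continuously to $\R$, and we normalize it by $\psi(0)=0$. Since the diameter of $Z$ lies between $1/2$ and $4$, the distortion theorems give
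\begin{equation}
\label{eq: psi}
\dist(\psi(w),Z)\asymp\psi^\#(w)\gtrsim(\im w)^2\qquad\text{for } \im w\le C.
\end{equation}
In the same region $\log\psi^\#$ is uniformly Lipschitz with respect to $d$.

Let $g:\R\to\R$ be the homeomorphism with $\psi\circ g=f\circ\psi$ and translation number $-\theta$. Let $\mu$ be the lift to $\R$ of its invariant probability measure. Under $\psi$, it corresponds to the harmonic measure of $Z$ seen from $\alpha$. Put
\[ v=g(0),\qquad \mathcal C_k=\{g^j(m)\mid 1\le j\le k,\ m\in\Z\}. \]
A \textit{branch of order $k$} is a holomorphic map $\Phi:\HH\to\HH$ such that $f^k\circ\psi\circ\Phi=\psi$. Compositions of branches are branches. A branch of positive order is not onto, because $\psi\circ\Phi$ omits $-Z$.

\begin{lem}
\label{lem: branches}
Branches have the following properties.
\begin{enumerate}
\item They are univalent. If $\Phi_1\neq\Phi_2$ have the same order and $U\subset\HH$ has Euclidean diameter less than one, then $\Phi_1(U)\cap\Phi_2(U)=\emptyset$.
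\item If an open interval $J$ is disjoint from $\mathcal C_k$ and $p\in\Z$, then $(g^k+p)^{-1}|_J$ extends to a branch of order $k$.
\item The extensions from the two sides of a point of $\mathcal C_k$ are different. The extensions $G_-$ and $G_+$ of $g^{-1}$ from $(v-1,v)$ and $(v,v+1)$ satisfy $\psi\circ G_-=-\psi\circ G_+$.
\end{enumerate}
\end{lem}

\begin{proof}
If $G$ has order one, then $\psi\circ G$ is a universal covering of $f^{-1}(\Omega)$ with deck group $2\Z$, and $G(w+2)=G(w)+1$. So $G$ is injective. Every branch of positive order is a composition of branches of order one. If $\Phi_1(w)=\Phi_2(w')$ with $w,w'\in U$, then $\psi(w)=\psi(w')$ and so $w=w'$. Uniqueness of lifts gives $\Phi_1=\Phi_2$.

At a point of $\partial Z$ other than $f(0)$, one local inverse of $f$ preserves $\partial Z$ and both of its sides. Lifting it and continuing over $\HH$ proves (2) for $k=1$. The general case follows by composition.

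The maps $\psi\circ G_\pm$ are square roots of $\psi-f(0)$, so they are equal or opposite. If they were equal, they would glue with the inverse of $f|_{\overline Z}$ to a continuous square root of $z-f(0)$ on a neighbourhood of $f(0)$, which is impossible. Finally, consider the two extensions at a point $g^j(m)\in\mathcal C_k$. After composition with $f^{k-j}\circ\psi$ they become opposite non-zero functions, so they are different.
\end{proof}

\subsection{Dynamical partitions}

Let $g_n=g^{q_n}+p_n$ and $\ell_n(x)=|g_n(x)-x|$. An \textit{interval of level $n$} is a closed interval of $\mu$-measure $\delta_n$, that is, one with endpoints $x$ and $g_n(x)$. We denote by $\pn$ the set of components of $\R\setminus\mathcal C_{q_n}$ and call them \textit{atoms}. Each atom has measure $\delta_{n-1}$ or $\delta_{n-1}+\delta_n$. For $J\in\pn$, let $T_J$ be the branch that extends $g_n^{-1}|_J$.

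The two parts of the next statement are the Uniform Bounds Theorem and the Quasidisk Approximation Theorem of \cite{DL}. The \textit{extremal width} of a family of curves is the reciprocal of its extremal length.

\begin{thm}[Dudko--Lyubich]
\label{thm: DL}
There is an absolute constant $K$ such that, for every $\theta$ of bounded type, the following hold.
\begin{enumerate}
\item Let $I$ be an interval of level $n$, and let $\widetilde I$ be its union with the two adjacent intervals of level $n$. The family of curves in the complement of $Z$ that join $\psi(I)$ to $\partial Z\setminus\psi(\widetilde I)$ has extremal width at most $K$.
\item There is a closed $K$-quasidisk $\widehat Z\supset\overline Z$ on which $f$ is injective.
\end{enumerate}
\end{thm}

We also recall the following estimate, proved in \cite[Appendix B]{dFdM}.

\begin{lem}[Yoccoz]
\label{lem: yoccoz}
Let $I_1,\dots,I_{a+1}$ be consecutive intervals and let $I=I_1\cup\dots\cup I_a$. Suppose that a diffeomorphism on $I$ with negative Schwarzian derivative sends each $I_j$ to $I_{j+1}$, and that $|I_1|,|I_a|\ge\sigma|I|$. Then, with constants depending only on $\sigma$,
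\[ |I_j|\asymp\frac{|I|}{\min\{j,a+1-j\}^2}\qquad\text{for } 1\le j\le a. \]
\end{lem}

We do not have a power law for $g$ at its singular point. Nevertheless, its partitions have the same geometry as those of a critical circle map.

\begin{prop}
\label{prop: real_bounds}
Let $n\ge3$ and $x\in\R$.
\begin{enumerate}
\item Two intervals of level $n$ that meet have comparable lengths.
\item We have $\ell_n(x)\ge4^{-q_{n+1}}$, and $\ell_m(x)\lesssim e^{-c(m-n)}\ell_n(x)$ for $m\ge n$.
\item If $n\ge4$ and the $\mu$-distance from $x$ to $\mathcal C_{q_n}$ is $t\delta_n$, then
\[ \ell_n(x)\asymp\frac{\ell_{n-1}(x)}{(1+t)^2}. \]
\end{enumerate}
In particular, for $n\ge4$,
\begin{equation}
\label{eq: two_levels}
\ell_n(x)\gtrsim\frac{\ell_{n-1}(x)}{a_{n+1}^2},\qquad \ell_n(g^j(0))\asymp\ell_{n-1}(g^j(0))\quad\text{if } -q_n<j\le q_n.
\end{equation}
\end{prop}

\begin{proof}
Lengths in $\R/\Z$ are harmonic measures in $\Omega$ seen from infinity. By symmetry, the arc $\psi(g^{-1}(I))$ has harmonic measure $|I|/2$ in the smaller domain $f^{-1}(\Omega)$. Therefore
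\begin{equation}
\label{eq: lipschitz}
|g^{-1}(I)|\ge|I|/2.
\end{equation}

Let $I$ have level $n$. The distance from $\theta$ to $\Z$ is at least $2\delta_n$, so $g^{-1}(I)$ does not overlap $\widetilde I$ modulo one. Thus the complement of $\widetilde I$ in the circle has length at least $|I|/2$. Let $I'$ be an adjacent interval of level $n$ with $|I'|<|I|/2$. The half-circles about its midpoint with radii between $|I'|$ and $|I|/2$ join $I$ to the complement of $\widetilde I$. Theorem \ref{thm: DL} gives $\log(|I|/2|I'|)\le\pi K$, and (1) follows.

The first $2q_{n+1}$ iterates of $I$ cover the circle, so \eqref{eq: lipschitz} gives the first part of (2). The second part follows from (1), since $\delta_m\ge2\delta_{m+2}$.

For (3) we first show that $\ell_n(x)\gtrsim\ell_{n-1}(x)$ when $x\in\mathcal C_{q_n}$. Suppose that the ratio tends to zero along a sequence of triples $(\theta,n,x)$. Rescale so that $x=0$ and $\ell_n(x)=1$. The two atoms $J_\pm$ adjacent to $0$ then converge to the two half-lines. By (1) we have $T_{J_\pm}(y)/y\asymp1$ for $y\in J_\pm$ with $|y|\ge C$. A subsequence of $T_{J_\pm}$ therefore converges to univalent maps $T_\pm:\HH\to\HH$ with the same property. By Section \ref{sc: univalent}, $T_\pm(w)/w$ has a positive non-tangential limit at infinity. Hence both $T_+(\HH)$ and $T_-(\HH)$ contain $iy$ for large $y$. By Hurwitz's theorem there is a bounded set $U$ such that $T_{J_+}(U)$ meets $T_{J_-}(U)$ far along the sequence. In the original coordinate the diameter of $U$ tends to zero. This contradicts Lemma \ref{lem: branches}.

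If $a_{n+1}\le10$, then (3) follows from (1). Otherwise, fill an atom $J$ with consecutive intervals of level $n$ and discard the first two and the last two. On the remaining ones $g_n$ has negative Schwarzian derivative, because its inverse is $T_J$. By the previous paragraph, the extreme intervals have length comparable to $|J|\asymp\ell_{n-1}(x)$, where $x\in J$. Now (3) follows from Lemma \ref{lem: yoccoz} and (1).
\end{proof}

For a bounded interval $J$, let $b_J$ be the point of $\HH$ at height $|J|$ above its midpoint.

\begin{lem}
\label{lem: base}
Let $n\ge4$, $a_{n+1}\ge3$ and $J\in\pn$. If $\Phi$ extends $(g^k+p)^{-1}|_J$, where $0\le k\le q_n$, then
\[ d\big(\Phi(b_J),b_{\Phi(J)}\big)\le C,\qquad\|D\Phi(b_J)\|\ge c. \]
\end{lem}

\begin{proof}
Let $I\subset J$ be the second interval of level $n$, counted from an endpoint of $J$. By Proposition \ref{prop: real_bounds} we have $|I|\asymp\dist(I,\partial J)\asymp|J|$. The endpoints of $\Phi(J)$ are, modulo one, of the form $g^j(0)$ with $-q_n<j\le q_n$. So \eqref{eq: two_levels} gives $|\Phi(I)|\asymp|\Phi(J)|$. Now apply Koebe's theorem on $\C_J$.
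\end{proof}

The next two lemmas describe the geometry near the critical point.

\begin{lem}
\label{lem: cone}
There is an absolute integer $m_0$ with the following property. If $w\in\HH$ satisfies $\re w\ge v$, $|w-v|<1/4$ and $|G_-(w)|\le c\,\ell_{m_0}(0)$, then
\[ \im G_-(w)\ge c\,|G_-(w)|. \]
\end{lem}

\begin{proof}
Choose $m_0\ge4$ so that all intervals of level at least $m_0$ are shorter than $1/10$. Let $x$ be real with $0<|x|\le c\,\ell_{m_0}(0)$. The interval between $0$ and $x$ has measure in $(\delta_{m+1},\delta_m]$ for some $m\ge m_0$. By \eqref{eq: two_levels},
\[ |x|\asymp\ell_m(0),\qquad t:=|g(x)-v|\asymp\ell_m(v). \]
Let $\pm$ be the sign of $x$, and consider the second interval of level $m$ on that side of $v$. Its length and its distance from $v$ are comparable to $t$, and its image under $G_\pm$ has length comparable to $|x|$. Koebe's theorem gives
\[ G_\pm\big(\D(v\pm t,t/2)\big)\supset\D(x,c|x|). \]
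The point $G_-(w)$ does not belong to the left-hand side. For the sign $+$ this follows from the disjointness in Lemma \ref{lem: branches}, and for the sign $-$ from univalence. Taking $x=\re G_-(w)$, if this is non-zero, proves the lemma.
\end{proof}

\begin{lem}
\label{lem: john}
For $0<t\le1$ we have $|\psi(it)|\lesssim\psi^\#(it)$.
\end{lem}

\begin{proof}
The critical point lies on the boundary of the quasidisk $\widehat Z$ of Theorem \ref{thm: DL}. The exterior of $\widehat Z$ is a uniform domain. It therefore contains an arc $\beta(l)$, $l>0$, issuing from $0$ and parametrized by length, with $cl\le\dist(\beta(l),Z)\le l$. Lift it to an arc $\tilde\beta$ in $\HH$ that lands at $0$, and stop this arc when it first reaches height one.

By \eqref{eq: psi}, $\psi^\#(\tilde\beta(l))\asymp l$. Thus $\tilde\beta$ has bounded hyperbolic speed in the parameter $\log l$. The function $\min\{\log\psi^\#,C\}$ is uniformly Lipschitz on $\HH$, so we also have $d(\tilde\beta(l),\tilde\beta(l'))\ge c|\log(l/l')|-C$. Hence $\tilde\beta$ is a quasigeodesic with absolute constants. By the Morse lemma, it passes within bounded distance of each point $it$ with $0<t\le1$. The inequality holds on $\tilde\beta$, and so it holds at $it$.
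\end{proof}

\subsection{Almost parabolic branches}

When $a_{n+1}$ is large, a definite part of the measure of each atom lies in a very short interval, just below a fixed point of $T_J$.

\begin{lem}
\label{lem: parabolic}
There are absolute constants $a_*\ge10$ and $c_0>0$ with the following property. Let $n\ge4$, $a=a_{n+1}\ge a_*$ and $J\in\pn$. Then $T_J$ has a unique fixed point $w_J=x_J+i\eta_J$ in $\HH$, and the following hold.
\begin{enumerate}
\item We have $x_J\in J$, $\dist(x_J,\partial J)>c_0|J|$ and $\eta_J\asymp|J|/a$. On $K_J=[x_J-\eta_J,x_J+\eta_J]$ we have $\ell_n\asymp|K_J|/a$, and $\mu(K_J)\asymp1/q_n$.
\item If $w=x_J+iy$ with $2\eta_J\le y\le c_0|J|$, then $d(w,T_J(w))$ is at most one and is comparable to $y/|J|$.
\item The multiplier $\lambda=T_J'(w_J)$ satisfies $|\lambda|<1$ and $|\lambda-1|\asymp1/a$. The set $\{\lambda^m\mid m\in\Z\}$ is $C/a$-dense in $\C\setminus\{0\}$ for the metric $|dz|/|z|$.
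\end{enumerate}
\end{lem}

\begin{proof}
Rescale $J$ to $(0,1)$ and consider any sequence of such maps with $a\to\infty$. By Lemma \ref{lem: base}, a subsequence converges on $\C_J$ to a univalent map $T$. Proposition \ref{prop: real_bounds} shows that $T$ is not the identity, and that the $\mu$-midpoints of $J$ accumulate at a fixed point $p\in(0,1)$ of $T$. The function $T(x)-x$ does not change sign, so $T'(p)=1$. If $T''(p)=0$, then $T'''(p)=0$ for the same reason. The Schwarzian derivative would vanish at $p$, so $T$ would be a M\"obius map, and hence the identity. Thus $p$ is a fixed point of multiplicity two.

The map $T_J$ has no fixed point in $J$. By compactness, when $a$ is large it has fixed points $w_J,\overline{w}_J$, with $\eta_J$ small, such that
\[ T_J(w)-w=u(w)(w-w_J)(w-\overline{w}_J) \]
on a disk $\D(x_J,c)$ that contains the $\mu$-midpoint of $J$. Here $u$ is holomorphic, real on the real axis, and $|u|\asymp1$. Uniqueness and $|\lambda|<1$ follow from the Schwarz lemma.

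The minimum of $|T_J(x)-x|$ on the real diameter of this disk is comparable to $\eta_J^2$. By Proposition \ref{prop: real_bounds} it is also comparable to $a^{-2}$. Assertions (1) and (2) follow, since $a\delta_n\asymp1/q_n$.

Finally, $\lambda=1+2i\eta_Ju(w_J)$ and $\im u(w_J)=O(\eta_J)$. Hence $\log\lambda=-\beta+i\vartheta$ with $|\vartheta|\asymp1/a$ and $0<\beta\lesssim1/a^2$. Let $m$ be an integer nearest to $2\pi/\vartheta$. The lattice $\Z\log\lambda+2\pi i\Z$ has the basis $\log\lambda$, $m\log\lambda-2\pi i$. Both vectors have length $O(1/a)$, which proves (3).
\end{proof}

For such an atom we write
\[ z_J=\psi(w_J),\qquad w_J(s)=x_J+ic_0|J|e^{-s}\quad(0\le s\le s_J), \]
where $s_J$ is defined by $\im w_J(s_J)=2\eta_J$. Thus $s_J=\log a_{n+1}+O(1)$, and $z_J$ is a fixed point of $f^{q_n}$ with multiplier $1/\lambda$. The curve $\psi(w_J(s))$ runs along one of the channels mentioned in the introduction.

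\section{Proof of Theorem \ref{thm: main}}

The argument has three steps. First we show that if the hyperbolic dimension is less than two, then every branch that keeps $w_J(s)$ reasonably close to $w_J(0)$ must contract exponentially in $s$. Next we show that the periodic points of adjacent atoms are close to each other. These facts will give many disjoint channels that shrink exponentially to one point, which Lemma \ref{lem: ahlfors} forbids.

\subsection{Hyperbolic sets}

For an irrational $\theta=[a_1,a_2,\dots]$ we use the bounded type approximations
\[ \theta_k=[a_1,\dots,a_k,1,1,1,\dots]. \]

\begin{prop}
\label{prop: narrowing}
Suppose that $\hd(P_\theta)<2$. There exist $\gamma,s_0>0$ with the following property. For each $n\ge4$ with $a_{n+1}\ge a_*$ there is $k(n)>n$ such that, for the polynomial $f_{\theta_k}$ with $k\ge k(n)$, every $J\in\pn$, every branch $S$ of order $q_n$ and every $s\in[s_0,s_J]$,
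\[ d\big(S(w_J(s)),w_J(0)\big)\le\gamma s\quad\Longrightarrow\quad\|DS(w_J(s))\|\le e^{-\gamma s}. \]
\end{prop}

\begin{proof}
Choose $D$ and $0<\gamma<1/10$ such that
\[ \hd(P_\theta)<D<\frac{2(1-2\gamma)}{1+3\gamma}. \]
The number $s_0$ will depend only on $D$ and $\gamma$. Write $q=q_n$ and $a=a_{n+1}$. Suppose that the implication fails for some $k>n$ and some $J,S,s$. Put
\[ T=T_J,\qquad b=w_J(0),\qquad w=w_J(s),\qquad w'=S(w). \]

\textit{Linearization.} The Koenigs map $\kappa=\lim\lambda^{-m}(T^m-w_J)$ is univalent on $\HH$ and satisfies $\kappa\circ T=\lambda\kappa$. Let $\nu=a\kappa^\#/|\kappa|$. By \eqref{eq: koebe},
\[ |\lambda-1|\,|\kappa(w)|=|\kappa(T(w))-\kappa(w)|\asymp d(w,T(w))\,\kappa^\#(w), \]
and likewise at $b$. Lemma \ref{lem: parabolic} gives $\nu(w)\asymp e^s$ and $\nu(b)\asymp1$. Since $d(w',b)\le\gamma s$ and $e^s\lesssim a$, for $s_0$ large we have
\[ |\kappa(w')-\kappa(b)|\le e^{2\gamma s}\kappa^\#(b)\le Ca^{-1}e^{2\gamma s}|\kappa(b)|\le\tfrac12|\kappa(b)|. \]
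Another application of \eqref{eq: koebe} gives $e^{-2\gamma s}\lesssim\nu(w')\lesssim e^{2\gamma s}$.

\textit{A system of contractions.} Let $\Delta$ be the closed disk with centre $\kappa(w)$ and radius $R=c\kappa^\#(w)$. We take $c$ so small that $2\Delta$ lies in the image under $\kappa$ of the hyperbolic ball of radius $1/2$ about $w$. As $d(w,w_J)\ge\log2$, the disk $2\Delta$ does not contain $0$. Consider the univalent maps
\[ \phi_m=\lambda^m\,\kappa\circ S\circ\kappa^{-1}:2\Delta\to\C, \]
for those $m\in\Z$ such that $\lambda^m\kappa(w')\in\Delta$.

Every such $m$ is non-negative. Otherwise $w'=T^{|m|}(w'')$ for a point $w''$ with $d(w'',w)\le1/2$. The Schwarz lemma would give
\[ d(w',w_J)\le d(w,w_J)+\tfrac12=d(b,w_J)-s+\tfrac12, \]
which contradicts $d(w',b)\le\gamma s$. Therefore $\phi_m=\kappa\circ T^m\circ S\circ\kappa^{-1}$. The map $h=\psi\circ\kappa^{-1}$ is univalent on $2\Delta$, and whenever $\phi_m(\Delta)\subset\Delta$ we have
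\begin{equation}
\label{eq: inverse_branches}
f_{\theta_k}^{q(m+1)}\circ h\circ\phi_m=h\qquad\text{on }\Delta.
\end{equation}

Since $|\lambda|^m\asymp|\kappa(w)/\kappa(w')|$, on $\Delta$ we have $|\phi_m'|\asymp\|DS(w)\|\,\nu(w')/\nu(w)$. By assumption $e^{-\gamma s}<\|DS(w)\|\le1$, so
\begin{equation}
\label{eq: derivatives}
e^{-(1+3\gamma)s}\lesssim|\phi_m'|\lesssim e^{-(1-2\gamma)s}.
\end{equation}
By Lemma \ref{lem: parabolic}, each point of $\Delta$ lies within $C|\kappa(w)|/a\asymp e^{-s}R$ of some point $\lambda^m\kappa(w')$. Take a square grid of mesh $C_1e^{-(1-2\gamma)s}R$ in $\frac12\Delta$, where $C_1$ is a large absolute constant, and choose one such $m$ for each vertex. We obtain
\[ N\asymp e^{2(1-2\gamma)s} \]
maps $\phi_m$. The sets $\phi_m(\Delta)$ lie in $\frac34\Delta$, and their mutual distances are at least $e^{-s}R$. Let $\sigma$ be the lower bound in \eqref{eq: derivatives}. If $s_0$ is large, then $|\phi_m'|\le1/2$ and $\log N/\log(1/\sigma)\ge D$.

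\textit{Passage to the limit.} Suppose now that, for a fixed $n$, the implication fails for infinitely many $k$. In this paragraph bounds may depend on $n$ but not on $k$. The numbers $s$ and $N$ are bounded. By Proposition \ref{prop: real_bounds}(2), $\eta_J$ is bounded below. Rescale $\Delta$ to the unit disk. By \eqref{eq: psi} and \eqref{eq: derivatives}, the maps $h$ and $\phi_m$ range in compact families of univalent maps.

The exponents $m$ are also bounded. Indeed, $z_J$ stays at a definite distance from the neutral fixed point, by \eqref{eq: psi}. Its limit points are therefore repelling periodic points of $f_\theta$, since a quadratic polynomial has at most one non-repelling cycle in $\C$. So $|\lambda|$ stays away from one, while $|\lambda|^m\asymp|\kappa(w)/\kappa(b)|\gtrsim e^{-3s}$.

Along a subsequence we obtain a system of contractions that satisfies the same estimates, and satisfies \eqref{eq: inverse_branches} for $f_\theta$. The image of its limit set under $h$, together with the intermediate iterates, is a hyperbolic set for $f_\theta$. By \eqref{eq: frostman} its dimension is at least $D$. This contradicts the choice of $D$.
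\end{proof}

\subsection{Adjacent periodic points}

In this subsection $\theta$ is of bounded type, $n\ge4$, $a=a_{n+1}\ge a_*$ and $q=q_n$. We let $J,J'$ be adjacent atoms of $\pn$.

We begin with the tame case, in which we use the concentration of $\mu$. The interval $K_J$ carries a definite part of the measure of $J$. We show that $\psi$ sends at least half of this mass close to $z_J$.

\begin{prop}
\label{prop: tame}
If $n$ is tame, then $|z_J-z_{J'}|\lesssim\psi^\#(w_J)+\psi^\#(w_{J'})$.
\end{prop}

\begin{proof}
Let $\mu_J$ be the restriction of $\mu$ to $K_J$, normalized to have mass one. We first bound its logarithmic energy. Let $x<y$ be points of $K_J$, and put $t=\mu([x,y])$. If $t\ge\delta_n$, then $|x-y|/|K_J|\gtrsim t/\mu(K_J)$ by Lemma \ref{lem: parabolic}(1). If $\delta_m\le t<\delta_{m-1}$ with $m>n$, then \eqref{eq: two_levels} gives
\[ \frac{|x-y|}{|K_J|}\gtrsim\frac{\ell_m(x)}{|K_J|}\gtrsim\frac{\delta_n}{\mu(K_J)}\prod_{j=n+1}^m\frac{c}{a_{j+1}^2}. \]
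In both cases
\[ \log\frac{|K_J|}{|x-y|}\le C+\log\frac{\mu(K_J)}{t}+C\sum_{j>n}(1+\log a_{j+1})\,\mathbf 1_{\{t<\delta_{j-1}\}}. \]
The set of pairs with $t<\delta_{j-1}$ has $\mu_J\times\mu_J$-measure at most $2\delta_{j-1}/\mu(K_J)\lesssim q_n/q_j$. By \eqref{eq: tame_sum},
\begin{equation}
\label{eq: energy}
\iint\log\frac{|K_J|}{|x-y|}\,d\mu_J(x)\,d\mu_J(y)\le C.
\end{equation}

Let $E$ be the set of $x\in K_J$ with $|\psi(x)-z_J|\ge R\,\psi^\#(w_J)$. Apply (B1) to the composition of $\psi$ with a conformal map from the unit disk onto $\D(x_J,2\eta_J)\cap\HH$ that sends $0$ to $w_J$. It shows that $E$ has capacity at most $CR^{-1/2}|K_J|$. The kernel in \eqref{eq: energy} is non-negative, so
\[ \mu_J(E)^2\log\big(R^{1/2}/C\big)\le C. \]
Fix an absolute $R$ for which this gives $\mu_J(E)\le1/2$. Then $\mu(K_J\setminus E)\gtrsim1/q$. The same holds for $J'$.

In the linearizing coordinate of $Z$, the measure $\mu$ is normalized arc length on the unit circle, and $J\cup J'$ corresponds to an arc of length $O(1/q)$. Let $\xi\in Z$ be the point that lies, in this coordinate, at depth $1/q$ below the midpoint of the arc. Seen from $\xi$, both sets
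\[ \partial Z\cap\D\big(z_J,R\,\psi^\#(w_J)\big),\qquad\partial Z\cap\D\big(z_{J'},R\,\psi^\#(w_{J'})\big) \]
have harmonic measure at least $c$. By (B2), $|\xi-z_J|\lesssim\psi^\#(w_J)$ and $|\xi-z_{J'}|\lesssim\psi^\#(w_{J'})$.
\end{proof}

In the Liouville case we use Ch\'eritat's parabolic explosion, which rests on the Yoccoz inequality; see \cite{BC1, BC2}. Here we allow complex parameters in $P_\theta$.

\begin{thm}[Buff--Ch\'eritat]
\label{thm: explosion}
Let $p/q$ be in lowest terms. For $0<|\varepsilon|<q^{-3}$, all fixed points of $P^q_{p/q+\varepsilon}$ are simple. There is a holomorphic function $\chi$ on $\D(0,q^{-3/q})$, vanishing only at $0$, such that for $u\neq0$ the point $\chi(u)$ has exact period $q$ under $P_{p/q+u^q}$ and
\[ P_{p/q+u^q}(\chi(u))=\chi(e^{2\pi ip/q}u). \]
\end{thm}

The only multiple fixed point of $P_{p/q}^q$ is the origin, and its multiplicity is $q+1$. Hence the fixed points of $P^q_{p/q+\varepsilon}$, apart from the origin and this \textit{exploding cycle}, are holomorphic functions of $\varepsilon\in\D(0,q^{-3})$, and their multipliers are never equal to one.

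\begin{prop}
\label{prop: liouville}
Suppose that $q$ is larger than an absolute constant and that $a\ge q^{10}$. If
\[ \tau:=\Big(\frac1q+\frac1{\log a}\Big)\log\frac{5}{|z_J|}\le1, \]
then $|z_J-z_{J'}|\lesssim\tau|z_J|$.
\end{prop}

\begin{proof}
Let $p=p_n$ and $\varepsilon_0=\theta-p/q$, so that $|\varepsilon_0|\asymp1/(aq^2)$. For $|\varepsilon|<q^{-3}$, the periodic points of $P_{p/q+\varepsilon}$ have modulus at most $3$. So the multiplier $\rho$ of any fixed point of its $q$-th iterate satisfies $|\rho-1|<9^q$.

We claim that $z_J$ corresponds to a point of the exploding cycle. If not, its multiplier is a holomorphic function $\rho(\varepsilon)\ne1$ on $\D(0,q^{-3})$, with $|\rho(\varepsilon_0)-1|\asymp1/a$. By Harnack's inequality, the positive harmonic function $\log(9^q/|\rho-1|)$ varies by a factor $1+O(1/q)$ on $|\varepsilon|\le q^{-4}$. Therefore
\[ |\rho(iq^{-4})-1|\lesssim a^{-1/2}\le q^{-5}. \]
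On the other hand, a non-zero periodic point of $z\mapsto\Lambda z+z^2$ is repelling and moves holomorphically throughout $|\Lambda|<1$. At $\Lambda=0$ we have $|\rho|=2^q$. Harnack's inequality for $\log|\rho|$ in this disk gives $\log|\rho|\gtrsim q(1-|\Lambda|)$. At $\varepsilon=iq^{-4}$ this reads $\log|\rho|\gtrsim q^{-3}$, a contradiction. The claim follows.

Now let $\rho(\varepsilon)$ be the multiplier of the exploding cycle. By the holomorphic index formula,
\[ \frac{1}{1-e^{2\pi iq\varepsilon}}+\frac{q}{1-\rho(\varepsilon)} \]
stays bounded as $\varepsilon\to0$. So $\rho-1$ has a simple zero at $0$. The function $H(\varepsilon)=(\rho(\varepsilon)-1)/(q^3\varepsilon)$ has no zeros in $\D(0,q^{-3})$, is bounded by $9^q$, and satisfies $|H(\varepsilon_0)|\asymp1/q$. Harnack's inequality gives $|H|\lesssim1/q$, and hence $|\rho-1|\lesssim q^{-2}$, on $|\varepsilon|\le q^{-4}$. For these parameters the cycle does not contain the critical point. Consequently
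\[ X(u)=\chi(u)+\tfrac12e^{2\pi i(p/q+u^q)} \]
satisfies $0<|X|<5$ on $U=\D(0,q^{-4/q})$. This function gives the position of the cycle in the coordinate centred at the critical point.

Next we locate $z_{J'}$. The map $g_{n-1}^{-1}$ sends a neighbourhood of the $\mu$-midpoint of one of the two atoms into the other, say of $J$ into $J'$. Its extension $\Phi$ from $J$ satisfies $\Phi\circ T_J=T_{J'}\circ\Phi$ near that midpoint, and therefore on $\HH$. Thus $\Phi(w_J)=w_{J'}$, and $f^{q_{n-1}}(z_{J'})=z_J$. Since $q_{n-1}p\equiv\pm1\pmod q$, in either order we have
\[ z_J=X(u_0),\qquad z_{J'}=X(e^{\pm2\pi i/q}u_0),\qquad u_0^q=\varepsilon_0. \]
Here $|u_0|q^{4/q}\le a^{-1/(2q)}$. So the hyperbolic distance in $U$ between $u_0$ and $e^{\pm2\pi i/q}u_0$ is $O(1/q+1/\log a)$. The function $\log(5/X)$ maps $U$ to the right half-plane. By the Schwarz lemma, its values at these two points differ by $O(\tau)$.
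\end{proof}

\subsection{End of the proof}Let $\theta$ be irrational and not of bounded type, and suppose that $\hd(P_\theta)<2$. Let $\gamma$ and $s_0$ be as in Proposition \ref{prop: narrowing}, let $A$ be as in Lemma \ref{lem: ahlfors}, and let $\mathcal N$ be as in Lemma \ref{lem: dichotomy}. Fix integers
\[ N>A/\gamma^2,\qquad M>N\,(16A/\gamma^2+2). \]
From now on constants may depend on $\theta$, $\gamma$ and $M$, but not on $n$ or $s$.

For each large $n\in\mathcal N$ we work with the polynomial $f_{\theta_{k(n)}}$. Its rotation number has the same $q_n$ and $a_{n+1}$ as $\theta$. In case (T), the index $n$ is tame for this rotation number as well. Put $l=\ell_{n-1}(0)$.

\medskip
\textbf{Step 1: the branches.} Let $J_1,\dots,J_M$ be the first $M$ atoms of $\pn$ to the right of $g_n(0)$. Their lengths are comparable to $l$, and they lie within $O(l)$ of $0$. Write $w_j(s)$, $w_j^*$, $s_j^*$ and $z_j$ for $w_{J_j}(s)$, $w_{J_j}$, $s_{J_j}$ and $z_{J_j}$.

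Let $\Psi_j$ be the branch of order $q_n-1$ that extends $g\circ g_n^{-1}|_{J_j}$. The interval $\Psi_j(J_j)$ lies to the right of $v$, within $O(\ell_{n-1}(v))$ of it, and $T_{J_j}=G_+\circ\Psi_j$. Define
\[ S_j=G_-\circ\Psi_j. \]
By Lemma \ref{lem: branches}, $\psi\circ S_j=-\psi\circ T_{J_j}$. In particular
\begin{equation}
\label{eq: symmetry}
\psi(S_j(w_j^*))=-z_j,\qquad\psi^\#(w_j^*)\asymp\psi^\#(S_j(w_j^*))\,\|DS_j(w_j^*)\|.
\end{equation}
The maps $T_{J_j}$ have different fixed points, so the $S_j$ are distinct branches of order $q_n$. Apply Lemma \ref{lem: base} to $\Psi_j$, and to $G_-$ on the atom with right endpoint $v$. We find that $d(S_j(w_j(0)),il)$ is bounded above and that $\|DS_j(w_j(0))\|$ is bounded below.

Rescale $\HH$ by $1/l$ and let $n\to\infty$ along a subsequence of $\mathcal N$. Note that $l\to0$, by Proposition \ref{prop: real_bounds}(2), and that $s_j^*\to\infty$. The $S_j$ converge to univalent maps $\widehat S_j:\HH\to\HH$. Their images are disjoint, by Lemma \ref{lem: branches} and Hurwitz's theorem. The curves $w_j(s)$ converge to geodesic rays $\widehat w_j(s)$, $s\ge0$. Put
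\[ \zeta_j(s)=\widehat S_j(\widehat w_j(s)). \]

The point $w_j(s)$ lies in the half-disk with diameter $J_j$. So $\Psi_j(w_j(s))$ lies in the half-disk with diameter $\Psi_j(J_j)$. Since $l/\ell_{m_0}(0)\to0$, Lemma \ref{lem: cone} applies for each fixed $s$ and all large $n$. It gives $\im\zeta_j(s)\ge c|\zeta_j(s)|$, and hence
\begin{equation}
\label{eq: cone_distance}
d\big(\zeta_j(s),\widehat w_j(0)\big)\le\big|\log|\zeta_j(s)|\big|+O(1).
\end{equation}

\medskip
\textbf{Step 2: most channels shrink exponentially.} Apply Lemma \ref{lem: ahlfors} to $\widehat S_1,\dots,\widehat S_M$ with $\zeta=0$. For a large fixed $s_1\ge s_0$, at most $16A/\gamma^2$ indices $j$ satisfy $\big|\log|\zeta_j(s_1)|\big|>\gamma s_1/4$. By the choice of $M$, there is a set $\mathcal I$ of $N$ consecutive indices that contains none of them. We may assume that $e^{-\gamma s_1}<\gamma$. By \eqref{eq: cone_distance}, we may also assume that
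\[ d\big(S_j(w_j(s_1)),w_j(0)\big)<\gamma s_1 \]
for $j\in\mathcal I$ and all large $n$.

As long as $s\ge s_1$ and $d(S_j(w_j(s)),w_j(0))\le\gamma s$, Proposition \ref{prop: narrowing} shows that the curve $S_j(w_j(s))$ has hyperbolic speed at most $e^{-\gamma s}<\gamma$. The inequality therefore persists on all of $[s_1,s_j^*]$. Since $d(w_j(s_j^*),w_j^*)=\log2$, we conclude, using \eqref{eq: koebe}, that
\begin{equation}
\label{eq: shrinking}
d\big(S_j(w_j(s)),S_j(w_j^*)\big)\lesssim e^{-\gamma s}\quad(s_1\le s\le s_j^*),\qquad\|DS_j(w_j^*)\|\to0.
\end{equation}
In particular $S_j(w_j^*)$ stays at bounded hyperbolic distance from $il$. After passing to a further subsequence, $S_j(w_j^*)/l$ converges to a point $\zeta_j^*\in\HH$, and
\begin{equation}
\label{eq: limit_point}
|\zeta_j(s)-\zeta_j^*|\lesssim e^{-\gamma s}\qquad(j\in\mathcal I,\ s\ge s_1).
\end{equation}

\medskip
\textbf{Step 3: the limit points coincide.} Let $r=\psi^\#(il)$. We claim that
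\begin{equation}
\label{eq: adjacent}
|z_j-z_{j+1}|=o(r)\qquad\text{whenever } j,j+1\in\mathcal I.
\end{equation}
By \eqref{eq: symmetry} and \eqref{eq: shrinking}, $\psi^\#(w_j^*)=o(r)$ for $j\in\mathcal I$. In case (T), the claim now follows from Proposition \ref{prop: tame}.

In case (L), we note that $-z_j$ is the image under $\psi$ of a point at bounded hyperbolic distance from $il$. Lemma \ref{lem: john} gives $|z_j|\lesssim r$. In the other direction, \eqref{eq: psi} gives
\[ |z_j|\ge\dist(-z_j,Z)\asymp r\gtrsim l^2. \]
By \eqref{eq: two_levels} and Proposition \ref{prop: real_bounds}(2), $\log(1/l)\lesssim n\lesssim\log q_n$. Thus
\[ \Big(\frac1{q_n}+\frac1{\log a_{n+1}}\Big)\log\frac5{|z_j|}\lesssim\frac{\log q_n}{q_n}+\frac{\log q_n}{\log a_{n+1}}\longrightarrow0, \]
and the claim follows from Proposition \ref{prop: liouville}.

The map $\psi$ is univalent on the strip $|\re w|<1/2$ in $\HH$. Hence the maps $w\mapsto(\psi(lw)-\psi(il))/r$ converge, along a subsequence, to a univalent map on $\HH$. By \eqref{eq: symmetry} and \eqref{eq: adjacent}, this map takes the same value at all the points $\zeta_j^*$ with $j\in\mathcal I$. These points are therefore equal to a single point $\zeta$.

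\medskip
\textbf{Step 4: contradiction.} For $j\in\mathcal I$, the point $\zeta$ is the limit of the univalent map $\widehat S_j$ along a ray that leaves every compact subset of $\HH$. So it does not belong to $\widehat S_j(\HH)$. Lemma \ref{lem: ahlfors} and \eqref{eq: limit_point} give
\[ N\gamma^2\le\limsup_{s\to\infty}\frac1{s^2}\sum_{j\in\mathcal I}\big(\log|\zeta_j(s)-\zeta|\big)^2\le A. \]
This contradicts the choice of $N$. Hence $\hd(P_\theta)=2$, and Theorem \ref{thm: main} is proved. \qed

\end{document}
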